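# Arithmeticity of quaternionic modular forms on SO(4,n), and on G₂ in odd weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cuspidal quaternionic modular forms on an orthogonal group of signature $(4,n)$ and rational rank four have a basis with cyclotomic Fourier coefficients, in every weight and at every congruence level. We also prove that every cusp form of weight at least 5 on $G_2$ is a restriction from $SO(4,4)$. This gives Pollack's arithmeticity conjecture for $G_2$ in all odd weights $\ell\ge5$. The same argument applies to $SU(2,m)$ in large weight.

## 1. Introduction

Let $G$ be the identity component of the real points of a quaternionic group over $\mathbb Q$ with a rational Heisenberg parabolic. Let $N$ be the unipotent radical of this parabolic and $Z$ the centre of $N$. Write $G(\mathbb Q)$ for the rational points lying in $G$, and put $(F|\gamma)(g)=F(\gamma g)$. Let $S_\ell(\Gamma)$ be the space of cuspidal quaternionic modular forms of weight $\ell$ and level $\Gamma$.

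The constant term of $F\in S_\ell(\Gamma)$ along $Z$ has an expansion
$$F_Z=\sum_{T>0}a_F(T)\,W_T$$
in explicit Whittaker functions [P1, HMY]. Call $F$ **arithmetic** if $a_{F|\gamma}(T)\in\mathbb Q^{\rm ab}$ for all $T$ and all $\gamma\in G(\mathbb Q)$. In adelic language, the coefficients $a_T(g_f)$ are cyclotomic for all $g_f$. The arithmeticity problem asks whether $S_\ell(\Gamma)$ has a basis with algebraic coefficients.

### Previous results

- Pollack conjectured a positive answer for the exceptional groups. He proved it for $G_2$ in **even** weight $\ell\ge6$, over $\mathbb Q^{\rm ab}$ [P3], and for $F_4,E_6,E_7,E_8$ of rational rank four, over $\overline{\mathbb Q}$ [P4].
- The introduction of [P4] explains that its converse theorem does not apply to types $B$ and $D$, and leaves those types open. For them, algebraicity was known for special forms, such as theta lifts from $Sp_4$ [P2].
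- For $U(2,m)$, it was known for theta lifts from $U(1,1)$ [HMY] and for certain Eisenstein series [Eis].

### New results

For $SO(V)$, a *congruence subgroup* means an arithmetic subgroup containing the image of a congruence subgroup of $\mathrm{Spin}(V)$. Thus the results also cover spin groups.

**Theorem A.** Let $V$ be a rational quadratic space of signature $(4,n)$ and Witt index 4. (The last condition is automatic for $n\ge7$.) For every $\ell\ge1$ and every congruence subgroup $\Gamma$, the space $S_\ell(\Gamma)$ has a basis of arithmetic forms.

**Theorem B.** In each case below, every cuspidal quaternionic form on $H$ of weight $\ell$ and congruence level is the restriction of a cusp form on a group as in Theorem A. At each congruence level, the cusp forms on $H$ have a basis of arithmetic forms.

1. $H$ is split $G_2$ or split $SO(4,3)$, and $\ell\ge5$.
2. $H=SO(V')$, where $V'$ has signature $(4,m)$, $m\ge3$, and Witt index 2 or 3, and $\ell\ge8$.
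3. $H=SU(V')$, where $V'$ is hermitian of signature $(2,m)$, $m\ge1$, over an imaginary quadratic field, and $\ell>\max(2m,6)$.

We do not treat $G_2$ in weights $\ell\le4$.

### Method

We start from an idea of Hilado, McGlade and Yan [HMY, §6], which builds on [P2]. They write the Whittaker function as a Fourier transform of an elementary homogeneous kernel. Quaternionic and holomorphic Fourier coefficients can then be compared with an archimedean constant independent of $T$. They use this for theta lifts.

We transform the orthogonal version of the kernel along a line and then along a plane. The resulting identity expresses *every* cusp form on $SO(4,n)$ as a series of holomorphic cusp forms on groups $SO(2,n-1)$. The appearance of holomorphic forms in this expansion is known from [JMNPR, McG].

We apply an automorphism of $\mathbb C$ to each holomorphic form and show that the new series converges and is automorphic. This plan, including the use of a quantitative Sturm bound, follows [P4]. Two ingredients make it work in types $B$ and $D$: Schlickewei's bound for small isotropic vectors, and a converse theorem using $SL_3$ in the style of Piatetski-Shapiro and Shalika. Theorem B uses a limiting argument in the spirit of [BLS].

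## 2. Preliminaries

Put $\psi(x)=e^{2\pi ix}$. Until §7, $V$ is as in Theorem A and $G=SO(V_{\mathbb R})^0$.

### 2.1 The group

Choose a maximal even lattice
$$L=\bigoplus_{i=1}^4(\mathbb Ze_i+\mathbb Zf_i)\oplus L_4,$$
where the $e_i,f_i$ are hyperbolic pairs. Put
$$V_1=\langle e_1,f_1\rangle^\perp,\qquad V_2=\langle e_1,f_1,e_2,f_2\rangle^\perp,\qquad L_i=L\cap V_i\quad(i=1,2).$$
Let $G_1=SO(V_{1,\mathbb R})^0$. Let $\Gamma_0$ be the stabilizer of $L$ in $G$, and $\Gamma_1=\Gamma_0\cap G_1$. By maximality and Eichler's criterion, $\Gamma_0$ and $\Gamma_1$ are transitive on the primitive isotropic vectors of $L$ and $L_1$ respectively.

Identify $\mathfrak g$ with $\wedge^2V_{\mathbb R}$ by $(a\wedge b)v=(b,v)a-(a,v)b$. For $x\in V_{i,\mathbb R}$ put $n_i(x)=\exp(e_i\wedge x)$, so that $n_i(x)v=v+(x,v)e_i$ for $v\in V_i$. For $t>0$, let $a_t$ multiply $e_1$ by $t$ and $f_1$ by $t^{-1}$, and fix $V_1$. Let $P_1$ be the group of all $n_1(x)a_th$ with $h\in G_1$.

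The orthonormal vectors $\epsilon_i=e_i/2+f_i$ span a positive 4-space $V^+$, with complement $V^-$ and stabilizer $K\subset G$. We have $G=P_1K$. Write $v^+$ for the projection to $V^+$, so that $e_i^+=\epsilon_i$, and write $\|v\|$ for the associated majorant norm.

Orient $E=\langle\epsilon_2,\epsilon_3,\epsilon_4\rangle$. Define $p:\mathfrak g\to E$ by projecting to $\wedge^2V^+$ and setting
$$p(\epsilon_1\wedge v)=v,\qquad p(v\wedge v')=v\times v'\qquad(v,v'\in E).$$
This is the projection onto one factor $\mathfrak{su}(2)$ of $\mathfrak{so}(V^+)$, which we call distinguished. It gives an action of $K$ on $E$ extending the natural action of $K\cap G_1$.

Let $\tau\cong\mathrm{Sym}^{2\ell}\mathbb C^2$ be the space of homogeneous polynomials of degree $\ell$ on the null cone of $E_{\mathbb C}$. For $x\in E_{\mathbb C}$, write $x^\ell\in\tau$ for $\zeta\mapsto(x,\zeta)^\ell$.

### 2.2 Quaternionic functions

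In the Cartan decomposition, $\mathfrak p_{\mathbb C}=\mathbb C^2\otimes W$, where the distinguished $SU(2)$ acts on the first factor. A smooth $F:G\to\tau$ is *quaternionic* if $F(gk)=k^{-1}F(g)$ and its derivative along $\mathfrak p$ has zero component in
$$\tau_1=\mathrm{Sym}^{2\ell-1}\mathbb C^2\otimes W.$$
This is Schmid's equation. It is elliptic, so its solutions are real analytic and are closed under locally uniform limits. The space $S_\ell(\Gamma)$ consists of the quaternionic functions that are cusp forms for $\Gamma$.

The next lemma and its proof also apply to the groups $H$ of Theorem B.

**Lemma 1.** Evaluation at $1$ is an isomorphism onto $\tau$ from the space of quaternionic functions that are $\tau$-isotypic under left translation by $K$. Write its inverse as $v\mapsto\Phi(\cdot)v$. Then:

(a) The centre of $U(\mathfrak g)$ acts on all quaternionic functions by one character.

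(b) There is $\alpha\in C_c(G,\mathrm{End}\,\tau)$, with $\alpha(xk)=\alpha(x)k$, such that $F(g)=\int_G\alpha(x)F(gx)\,dx$ for all quaternionic $F$.

*Proof.* Suppose the first nonzero Taylor term of $F\circ\exp$ on $\mathfrak p$ has degree $j$. Schmid's equation says that this tensor is symmetric under exchanging a $\mathbb C^2$-index from $\mathfrak p$ with one from $\tau$. It is therefore symmetric in all $2\ell+j$ such indices, and has $SU(2)$-type $\mathrm{Sym}^{2\ell+j}$. If $F$ is $\tau$-isotypic, then $j=0$. This proves injectivity. Evaluation is $K$-equivariant and nonzero solutions exist (§3), so it is also surjective.

Thus the $\tau$-isotypic projection of any quaternionic $F$ is $\Phi(\cdot)F(1)$. A central element $D$ commutes with this projection, so $(DF)(1)=(D\Phi)(1)F(1)$. The operator $(D\Phi)(1)$ is scalar by Schur's lemma. Translating gives (a).

For (b), take $\alpha(x)=\beta(x)\Phi(x)^{-1}$, where $\beta$ is a bi-$K$-invariant bump function of integral 1 supported near $K$. The map $F\mapsto\int\alpha F$ is $K$-equivariant, so it factors through the projection and equals $F(1)$. ∎

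By (a) and Harish-Chandra's theorem, $S_\ell(\Gamma)$ is finite-dimensional.

### 2.3 Whittaker functions

Let $MN$ be the stabilizer of $\langle e_1,e_2\rangle$ in $G$, where $M$ also stabilizes $\langle f_1,f_2\rangle$. Put $z=e_1\wedge e_2$, so that $Z=\exp(\mathbb Rz)$. Define $\nu$ by $mz=\nu(m)z$.

For $T=(y,v)\in V_{2,\mathbb R}^2$, put
$$\chi_T\big(\exp(e_1\wedge x_1+e_2\wedge x_2+cz)\big)=\psi\big((y,x_1)+(v,x_2)\big).$$
Define $T\cdot m$ by $\chi_{T\cdot m}(u)=\chi_T(mum^{-1})$. The group $SL_2=SL(\langle e_1,e_2\rangle)\subset M$ acts by change of basis on the pair $T$.

Write $T>0$ if $y,v$ span a positive plane and $\det(v^+,y^+,\epsilon_2)>0$. These $T$ form one $M^0$-orbit.

**Fact W** ([P1, Theorem 1.2.1 and the discussion following it]). Only characters $\chi_T$ with $T>0$ occur in $F_Z$ for a cusp form $F$. For $T>0$, the left $(N,\chi_T)$-equivariant quaternionic functions of moderate growth form a line. The standard generators satisfy
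$$W_T(mg)=\nu(m)^\ell|\nu(m)|\,W_{T\cdot m}(g).\tag{1}$$

The law (1) determines the family $W_T$ up to one overall constant. That constant does not affect our theorems.

### 2.4 Holomorphic forms

For $y\in V_1$ with $(y,y)>0$, let $\mathcal D_y$ be the set of $w\in V_{1,\mathbb C}$ satisfying
$$(w,y)=(w,w)=0,\qquad (w,\bar w)>0,\qquad \det(y^+,\mathrm{Re}\,w^+,\mathrm{Im}\,w^+)<0.$$
This is the cone over the hermitian domain of $V_1\cap y^\perp$, a space of signature $(2,n-1)$. We have $h\mathcal D_y=\mathcal D_{hy}$ for $h\in G_1$.

A modular form of weight $\ell$ is a holomorphic function $f$ on $\mathcal D_y$, homogeneous of degree $-\ell$ and invariant under a congruence subgroup. It is cuspidal exactly when
$$\|f\|:=\sup_w\,(w,\bar w)^{\ell/2}|f(w)|<\infty.$$
At each nonzero rational isotropic $e\in V_1\cap y^\perp$, it has a Fourier expansion in the functions
$$q_{e,\lambda}(w)=(w,e)^{-\ell}\,\psi\big(-(w,\lambda)/(w,e)\big).$$
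Here $\lambda\in V_1$ is orthogonal to $y$ and $e$ and runs over representatives modulo $\mathbb Qe$. Changing a representative multiplies $q_{e,\lambda}$ by a root of unity.

**Fact Q** (the $q$-expansion principle; [Ha], and the "rational $q$-expansion principle" in [HM, §4]). Let $\sigma\in\mathrm{Aut}(\mathbb C/\mathbb Q^{\rm ab})$ and let $f$ be a cusp form. There is a cusp form $f^\sigma$ whose Fourier coefficients at every $e$ are the $\sigma$-conjugates of those of $f$.

It follows that $(f\circ\gamma)^\sigma=f^\sigma\circ\gamma$ for $\gamma\in G_1(\mathbb Q)$. For $y\in V_2$, we write $q_\lambda=q_{e_2,\lambda}$ with $\lambda\in V_2\cap y^\perp$.

## 3. The kernel and its Fourier transforms

For $0\ne x\in E$ and $X\in\mathfrak g$, put
$$A(x)=\frac{x^\ell}{|x|^{2\ell+1}},\qquad B_X(g)=A\big(p(g^{-1}X)\big).$$
For null $\zeta$ we have
$$A(x)(\zeta)=\frac{(-1)^\ell}{(2\ell-1)!!}\,\partial_\zeta^\ell\,|x|^{-1}.\tag{2}$$
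We use two classical integrals, valid for $a,\rho>0$:
$$\int_{\mathbb R}\frac{\psi(as)\,ds}{\sqrt{s^2+\rho^2}}=2K_0(2\pi a\rho),\qquad
\int_{\mathbb R}2K_0\big(2\pi a\sqrt{r^2+\rho^2}\big)\psi(br)\,dr=\frac{e^{-2\pi\rho\sqrt{a^2+b^2}}}{\sqrt{a^2+b^2}}.\tag{3}$$

**Lemma 2** (cf. [P2, Theorem 3.3.1]). $B_X$ is quaternionic wherever it is defined.

*Proof.* Write $V^+_{\mathbb C}=\mathbb C^2\otimes\mathbb C^2$, with the product of two determinant pairings $[\,,]$. The null cone of the distinguished factor is parametrized by $\xi(s)=(s\otimes t_1)\wedge(s\otimes t_2)$, where $t_1,t_2$ is a basis. Up to a constant,
$$B_X=P^\ell\,\mathrm{disc}(P)^{-\ell-1/2},\qquad P(s)=(X,g\xi(s)).$$

Fix $t\in\mathbb C^2$ and $w\in V^-$. Let $D_{s'}$ be the right derivative along $(s'\otimes t)\wedge w$, and let $D_1,D_2$ correspond to the standard basis. Schmid's equation is $\partial_{s_2}D_1F=\partial_{s_1}D_2F$, for all $t,w$.

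We have $D_{s'}P=[s',s]\,l(s)$ for a linear form $l$. The required identity in $(P,l)$ is linear in $l$, homogeneous in $P$, and $SL_2(\mathbb C)$-covariant. So it suffices to take $P=s_1s_2$ and $l=s_1$. Then $D_1P=P$ and $D_2P=-s_1^2$, whence
$$D_1B_X=-(\ell+1)s_1^\ell s_2^\ell,\qquad D_2B_X=-\ell s_1^{\ell+1}s_2^{\ell-1}.$$
These satisfy the equation. ∎

For $T=(y,v)$, put $X_T=e_1\wedge v-e_2\wedge y$.

**Lemma 3.** For $T>0$ we may take
$$W_T(g)=\int_{\mathbb R}B_{X_T+sz}(g)\,\psi(s)\,ds.\tag{4}$$
This function vanishes nowhere. It decays exponentially as $T\to\infty$ with $T>0$, locally uniformly in $g$.

*Proof.* We have $p(z)=\epsilon_2$ and $p(X_T)=v^++y^+\times\epsilon_2\perp\epsilon_2$. Since $T>0$,
$$|p(X_T)|^2=|v^+|^2+|y^+|^2+2\det(v^+,y^+,\epsilon_2)\ge\tfrac12(\|v\|^2+\|y\|^2).$$
By (2) and (3), the integral at $g=1$ is given by the $\ell$-th derivatives of $K_0(2\pi|x_\perp|)\psi(-(x,\epsilon_2))$ at $x=p(X_T)$. Here $x_\perp$ is the component orthogonal to $\epsilon_2$. So it decays exponentially as $T\to\infty$ and grows at most polynomially as $T\to0$. At a null $\zeta\perp\epsilon_2$ it is a nonzero multiple of $K_\ell(2\pi|p(X_T)|)$.

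Next,
$$\exp(e_1\wedge x_1+e_2\wedge x_2+cz)X_T=X_T+\big((y,x_1)+(v,x_2)\big)z,$$
$$m^{-1}(X_T+sz)=\nu(m)^{-1}(X_{T\cdot m}+sz).$$
These give the $\chi_T$-equivariance and the law (1). As $G=NM^0K$, the integral is defined everywhere, has moderate growth, and has the stated properties. It is quaternionic by Lemma 2. Now apply Fact W. ∎

Given $h\in G_1$, abbreviate $v'=(h^{-1}v)^+\in E$ for $v\in V_{1,\mathbb R}$. For $(y,y)>0$, there is a null vector $\omega\in E_{\mathbb C}$, unique up to $\mathbb C^\times$, with $\omega\perp y'$ and $\det(y',\mathrm{Re}\,\omega,\mathrm{Im}\,\omega)<0$. Then $h\omega\in\mathcal D_y$, and every point of $\mathcal D_y$ arises this way.

For $f$ homogeneous of degree $-\ell$ on $\mathcal D_y$, define
$$\Psi_y(f)(n_1(x)a_thk)=\frac{(2\pi i)^\ell}{(2\ell-1)!!}\,\psi((y,x))\,\frac{t^{\ell+1}e^{-2\pi t|y'|}}{|y'|}\,f(h\omega)\;k^{-1}\omega^\ell.\tag{5}$$
This is well defined, since the formula is equivariant under $P_1\cap K=G_1\cap K$.

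**Proposition 4.** If the pair $(y,\lambda)$ is positive in the sense of §2.3 and $\lambda\perp y$, then
$$\int_{\mathbb R}W_{(y,\lambda+ry)}\,dr=\Psi_y(q_\lambda).$$

*Proof.* Formula (4) gives $W_{(y,v)}|n_1(rf_2)=W_{(y,v+ry)}$. So both sides transform by $\psi((y,x))$ under $n_1(x)$, and it suffices to evaluate at $a_th$. There the left side is
$$t^{\ell+1}\iint A(x_0+ry'+se_2')\,\psi(s)\,ds\,dr,\qquad x_0=\lambda'+t\,y'\times e_2'.$$

The span of $\lambda,y,e_2$ is positive semidefinite, so $\lambda',y',e_2'$ is a basis of $E$ for every $h$. Its determinant is positive because $G_1$ is connected. Let $\eta$ be the unit vector along $y'\times e_2'$. Then $(x_0,\eta)>0$.

Let $\kappa\in\langle y',e_2'\rangle$ satisfy $(\kappa,y')=0$ and $(\kappa,e_2')=1$. Then $|\kappa|\,|y'\times e_2'|=|y'|$, and we may take $\omega=\kappa-i|\kappa|\eta$. Use orthonormal coordinates on $\langle y',e_2'\rangle$ with first axis along $e_2'$. For $(x,\eta)>0$, (3) gives
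$$\iint|x+ry'+se_2'|^{-1}\psi(s)\,ds\,dr=|y'|^{-1}\psi(-(\omega,x)).$$
Apply (2) and put $x=x_0$. Since $(h\omega,e_2)=1$ and $(\omega,x_0)=(h\omega,\lambda)-it|y'|$, we obtain (5) with $f=q_\lambda$. ∎

## 4. Expansion in holomorphic forms

For a function $\Theta$ periodic under a rational lattice in $n_1(V_{1,\mathbb R})$, let $\Theta_y$ be its Fourier coefficient at the character $n_1(x)\mapsto\psi((y,x))$.

**Lemma 5.** Let $\Theta=\sum_{T>0}a(T)W_T$, with $T$ in a rational lattice, converge absolutely and locally uniformly. Suppose $a(y,v+dy)=a(y,v)$ for some integer $d>0$. Let $y\in V_2$. If $(y,y)\le0$, then $\Theta_y=0$. Otherwise
$$\Theta_y=\Psi_y\Big(\sum_\lambda b(\lambda)q_\lambda\Big),\qquad b(\lambda)=\frac1d\sum_{r\in\mathbb Q/d\mathbb Z}a(y,\lambda+ry),$$
and the $q$-series converges locally uniformly on $\mathcal D_y$.

*Proof.* Taking the coefficient along $n_1(V_{2,\mathbb R}+\mathbb Re_2)$ keeps exactly the terms $T=(y,v)$. What remains is
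$$\frac1d\int_0^d\sum_va(y,v)W_{(y,v+ry)}\,dr.$$
Unfold and apply Proposition 4. The convergence is inherited from $\Theta$ through (5). ∎

**Proposition 6.** Every $F\in S_\ell(\Gamma)$ has a unique expansion
$$F=\sum_{y\in V_1,\ (y,y)>0}\Psi_y(f_{F,y})$$
in holomorphic cusp forms $f_{F,y}$ of weight $\ell$. For $x\in V_1$, rational $t>0$ and $\gamma\in G_1(\mathbb Q)$,
$$f_{F|n_1(x),y}=\psi((y,x))f_{F,y},\qquad f_{F|a_t,ty}=t^{\ell+2}f_{F,y},\qquad f_{F|\gamma,y}=f_{F,\gamma y}\circ\gamma.\tag{6}$$
The numbers $a_{F|\gamma}(T)$, for all $T$ and $\gamma\in G(\mathbb Q)$, determine $F$.

*Proof.* For $y\in V_2$ we have $F_y=(F_Z)_y$, so Lemma 5 applies. For arbitrary $y\in V_1$, the space $V_1\cap y^\perp$ contains a hyperbolic plane. Witt's theorem moves $y$ into $V_2$, and composing with reflections in $V_2$ puts the isometry in $G_1(\mathbb Q)$. This proves the expansion with holomorphic $f_{F,y}$, and also the last assertion.

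The rules (6) follow from (5). The third rule shows that $f_{F,y}$ is modular.

Finally, $F_y$ is bounded because $F$ is. Given $w\in\mathcal D_y$, take $t=1$ and $hE=\langle y,\mathrm{Re}\,w,\mathrm{Im}\,w\rangle$ in (5). Then $|y'|^2=(y,y)$, and we get $\|f_{F,y}\|<\infty$. ∎

Fix $F$, and shrink $\Gamma$ so that it is normal in $\Gamma_0$. The set $\mathcal F=\{F|\gamma:\gamma\in\Gamma_0\}$ is finite. Choose $d$ with $n_i(dL_i)\subset\Gamma$ for $i=1,2$, and put $\Lambda_i=d^{-1}L_i^*$. For forms in $\mathcal F$, only $y\in\Lambda_1$ and $T\in\Lambda_2^2$ occur. Inner products on $\Lambda_1$ have bounded denominators.

Let $y\in\Lambda_2$ have positive norm. For $c\in\mathbb Q$, put $\gamma_c=n_2(cy/(y,y))$. This element fixes $e_2$ and sends $y$ to $y+ce_2$. Translation by $\gamma_c$ multiplies the coefficient at $(y,\lambda+ry)$ by $\psi(cr)$.

Hence, for $F'\in\mathcal F$ and $c\in d^{-1}\mathbb Z$, the $q_\lambda$-coefficient of $f_{F',y+ce_2}\circ\gamma_c$ is
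$$b_c(\lambda)=\frac1d\sum_{r\in\mathbb Q/d\mathbb Z}\psi(cr)\,a_{F'}(y,\lambda+ry).\tag{7}$$
This sum has $O((y,y)^{1/2})$ nonzero terms, because that bounds the divisibility of $y$ in $\Lambda_2$. By finite Fourier inversion, $a_{F'}(y,\lambda+ry)$ is $d$ times the mean over $c$ of $\psi(-cr)b_c(\lambda)$. Both relations have coefficients in $\mathbb Q^{\rm ab}$.

## 5. The conjugates grow polynomially

The following lemma is due to Schlickewei [Sch]. We include a proof in the form we need.

**Lemma 7.** Let $\Lambda$ be a nondegenerate integral lattice of Witt index $k\ge1$, and let $\|\cdot\|$ be any majorant. There is a primitive isotropic $e\in\Lambda$ with $\|e\|^{2k}\ll|\det\Lambda|$. The implied constant depends only on the rank.

*Proof.* Choose a totally isotropic sublattice $I$ of rank $k$ and least covolume. Let $v\in\Lambda\setminus I$ have distance $\delta$ from $I_{\mathbb R}$. The lattice $I+\mathbb Zv$ has covolume $\delta\,\mathrm{covol}(I)$. On it,
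$$(x+jv,x+jv)=j\cdot l(x+jv),\qquad l(x+jv)=2(x,v)+j(v,v).$$
The linear form $l$ is integral. It is nonzero because the Witt index is $k$.

The linear form $j$ has norm $1/\delta$. On the unit sphere, a product of two linear forms attains in absolute value at least half the product of their norms. Since $|(u,u)|\le\|u\|^2$, we get $\|l\|\le2\delta$.

The kernel of $l$ in $I+\mathbb Zv$ is totally isotropic of rank $k$, with covolume at most $2\delta^2\mathrm{covol}(I)$. So $\delta^2\ge1/2$. Minkowski's theorem for $\Lambda/I$ now gives
$$\mathrm{covol}(I)\ll\mathrm{covol}(\Lambda)=|\det\Lambda|^{1/2}.$$
Apply Minkowski's theorem to $I$. ∎

Fix $\sigma\in\mathrm{Aut}(\mathbb C/\mathbb Q^{\rm ab})$. Implied constants may now depend on $V$, $F$ and $\sigma$. Let $D(T)$ be the Gram determinant of $T$.

**Proposition 8.** For some $C$, we have $\|f^\sigma_{F,y}\|\ll(y,y)^C$ and $|\sigma(a_F(T))|\ll D(T)^C$.

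*Proof.* Put
$$\mu(R)=\max\{\|f^\sigma_{F',y}\|:F'\in\mathcal F,\ y\in\Lambda_1,\ 0<(y,y)\le R\}.$$
This is finite by (6) and Fact Q, because $\Gamma_1$ has finitely many orbits on these $y$.

For $y\in V_2$, a point of $\mathcal D_y$ with $(w,e_2)=1$ has the form
$$w=f_2+(X+iY)-\tfrac12(X+iY,X+iY)e_2.$$
Here $X,Y$ lie in the Lorentzian space $V_{2,\mathbb R}\cap y^\perp$, and $-Y$ ranges over the open cone that contains the indices $\lambda$. Put $u_\lambda=|(\lambda,Y)|$. Then
$$(w,\bar w)=2(Y,Y),\qquad |q_\lambda(w)|=e^{-2\pi u_\lambda},\qquad u_\lambda^2\ge(\lambda,\lambda)(Y,Y).$$
For a cusp form $f=\sum b(\lambda)q_\lambda$, integrating over $X$ at $Y=-\lambda/(\lambda,\lambda)$ gives
$$|b(\lambda)|\le e^{2\pi}(\lambda,\lambda)^{\ell/2}\|f\|.\tag{8}$$

*Step 1: coefficients in terms of $\mu$.* Let $T>0$ lie in $\Lambda_2^2$, and put $D=D(T)$. The group $SL_2(\mathbb Z)\subset\Gamma_0$ permutes $\mathcal F$. By reduction of binary forms, we may assume $T=(y,\lambda+ry)$ with $\lambda\perp y$ and $(y,y)\le2\sqrt D$. Then $(\lambda,\lambda)=D/(y,y)\ll D$. Apply $\sigma$ to the inverse of (7) and use (8). This gives
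$$|\sigma(a_{F'}(T))|\ll D^{\ell/2}\mu(2\sqrt D)\qquad(F'\in\mathcal F).\tag{9}$$

*Step 2: choosing a cusp.* Let $F'\in\mathcal F$, let $y_1\in\Lambda_1$ have $(y_1,y_1)=R\ge1$, and let $w_1\in\mathcal D_{y_1}$. The lattice $L_1\cap y_1^\perp$ has determinant $O(R)$. It has Witt index 2, since $V_1$ has Witt index 3.

For the majorant attached to $w_1$, an isotropic vector has $\|e\|^2=4|(w_1,e)|^2/(w_1,\bar w_1)$. Lemma 7 therefore gives a primitive isotropic $e\in L_1\cap y_1^\perp$ with
$$|(w_1,e)|^2\ll R^{1/2}(w_1,\bar w_1).$$

Move $(F',y_1,w_1)$ by $\Gamma_1$ so that $e=e_2$. Then $y_1=y+ce_2$ with $y\in\Lambda_2$ and $c\in d^{-1}\mathbb Z$. Put
$$f=f^\sigma_{F',y_1}\circ\gamma_c=\sum_\lambda b(\lambda)q_\lambda,\qquad w=\gamma_c^{-1}w_1,$$
and scale so that $(w,e_2)=1$. These moves preserve the sup norm and the normalized absolute value at the chosen point. We now have
$$(Y,Y)\gg R^{-1/2}.\tag{10}$$

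*Step 3: counting indices.* The indices $\lambda$ have positive norm and lie in the projection of $\Lambda_2$ to $y^\perp$. Nonzero inner products in this lattice have absolute value $\gg1/R$.

Use the majorant attached to $Y$. For $U\ge1$, (10) shows that the indices with $u_\lambda\le U$ lie in a ball of radius $\rho\ll R^{1/4}U$. Let $\lambda_1\ne\lambda_2$ be two of them, with difference $\delta$. If $\delta$ were orthogonal to both, it would be isotropic in the negative definite space $\lambda_1^\perp$. This is impossible, so $\|\delta\|\gg1/(R\rho)$.

By packing in dimension $n-1$, there are $O((RU)^{2n})$ such indices. Therefore
$$\sum_\lambda u_\lambda^\ell e^{-\pi u_\lambda}\ll R^{2n}.\tag{11}$$

*Step 4: the recursion.* Put $\beta_\lambda=|b(\lambda)|(\lambda,\lambda)^{-\ell/2}$. Then
$$(w,\bar w)^{\ell/2}|f(w)|\ll\sum_\lambda\beta_\lambda u_\lambda^\ell e^{-2\pi u_\lambda}.$$

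- If $(\lambda,\lambda)>R^{3/4}$, then $u_\lambda\gg R^{1/8}$ by (10), and $\beta_\lambda\ll\|f\|$ by (8).
- If $(\lambda,\lambda)\le R^{3/4}$, every $T$ in (7) has $D(T)=R\cdot(\lambda,\lambda)\le R^{7/4}$. So (7) and (9) give $\beta_\lambda\ll R^{(\ell+1)/2}\mu(2R^{7/8})$.

Use (11) and take the supremum over $w_1$. For some $c_0>0$,
$$\|f^\sigma_{F',y_1}\|\ll R^{2n}e^{-c_0R^{1/8}}\|f^\sigma_{F',y_1}\|+R^{2n+(\ell+1)/2}\mu(2R^{7/8}).$$
The norm is finite, so the first term can be absorbed for large $R$. With $C_1=2n+\ell+1$ and $R_0$ large, this yields
$$\mu(R)\le\max\big(\mu(R_0),\,R^{C_1}\mu(R^{9/10})\big).$$
Iterating gives $\mu(R)\le\mu(R_0)R^{10C_1}$ for $R\ge1$. Together with (9), this proves the proposition. ∎

## 6. Proof of Theorem A

For a cusp form $F$ of any congruence level, define
$$F^\sigma=\sum_{(y,y)>0}\Psi_y(f^\sigma_{F,y}).$$
For the $y$ that occur, $1\ll(y,y)\le|y'|^2$ and $\|h^{-1}y\|^2\le2|y'|^2$. By (5) and Proposition 8, the sum of the norms of the terms at $n_1(x)a_thk$ is
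$$\ll t^{\ell+1}\sum_{y\in\Lambda_1,\ (y,y)>0}|y'|^{2C}e^{-2\pi t|y'|}.\tag{12}$$
So the series converges locally uniformly. Each term is quaternionic: move $y$ into $V_2$, expand in the $q_\lambda$, and use Proposition 4. Hence $F^\sigma$ is quaternionic.

We will show that, for all $\gamma\in G(\mathbb Q)$,
$$(F|\gamma)^\sigma=F^\sigma|\gamma\quad\text{for all }F.\tag{13}$$
The $\gamma$ satisfying (13) form a group. It contains $P_1(\mathbb Q)$, by (6) and Fact Q.

**Step 1: the Fourier coefficients.** We claim that
$$(F^\sigma)_Z=\sum_{T>0}\sigma(a_F(T))W_T.\tag{14}$$
The right side, call it $\Theta$, converges by Proposition 8 and Lemma 3. Both sides have Fourier coefficients along $n_1$ only at vectors $y+ce_2$ with $y\in V_2$, $(y,y)>0$ and $c\in\mathbb Q$.

The series $\Theta|\gamma_c$ has coefficients $\sigma(a_{F|\gamma_c}(T))$, because $\sigma$ fixes roots of unity. Lemma 5 then gives
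$$(\Theta|\gamma_c)_y=\Psi_y(f^\sigma_{F|\gamma_c,y})=(F^\sigma|\gamma_c)_y.$$
So the two sides of (14) have the same coefficient at $y+ce_2$. This proves the claim.

From (14) and (1),
$$((F|m)^\sigma)_Z=(F^\sigma)_Z|m\qquad(m\in SL_2(\mathbb Q)).\tag{15}$$

**Step 2: (13) holds for $SL_3(\mathbb Q)$.** Let $I=\langle e_1,e_2,e_3\rangle$. Embed $SL_3=SL(I)$ in $G$, acting dually on $\langle f_1,f_2,f_3\rangle$. It normalizes the abelian group $U=\exp(\wedge^2I_{\mathbb R})$, and $Z\subset U\subset P_1$. The function $F^\sigma$ is invariant under $\Gamma\cap U$.

Let a superscript $[x]$, for $x\in I$, denote the Fourier coefficient along $U$ at the character
$$\exp X\mapsto\psi\big(x\wedge X/(e_1\wedge e_2\wedge e_3)\big).$$
Call $(x,\gamma)\in I\times SL_3(\mathbb Q)$ *good* if
$$((F|\gamma)^\sigma)^{[\gamma^{-1}x]}=(F^\sigma)^{[x]}|\gamma\quad\text{for all }F.$$
Regard $(x,\gamma)$ as an arrow from $x$ to $\gamma^{-1}x$. Good arrows are closed under composition and inversion. Two kinds are known to be good:

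- those with $\gamma e_1=e_1$, since then $\gamma\in P_1(\mathbb Q)$;
- those with $x\in\langle e_1,e_2\rangle$ and $\gamma\in SL_2(\mathbb Q)$, by (15), since the character is then trivial on $Z$.

An arrow of the first kind takes any $x\ne0$ into $\langle e_1,e_2\rangle$. One of the second kind then takes it to $e_1$. Every arrow from $e_1$ to itself is of the first kind. So all arrows with $x\ne0$ are good.

All arrows with $x=0$ are good as well, because $SL_2(\mathbb Q)$ and the stabilizer of $e_1$ generate $SL_3(\mathbb Q)$. Thus the two sides of (13) have the same Fourier expansion along $U$.

**Step 3: (13) holds for $G(\mathbb Q)$.** The stabilizer of $e_1$ in $G(\mathbb Q)$ lies in $P_1(\mathbb Q)$. So it suffices to show that $P_1(\mathbb Q)$ and $SL_3(\mathbb Q)$ generate a group that is transitive on nonzero isotropic vectors.

Some $n_1(x)$ moves any such vector into $\mathbb Qe_1$, $\mathbb Qf_1$ or $V_1$. In the first two cases, $SL_3(\mathbb Q)$ then moves it into $V_1$. Finally, $G_1(\mathbb Q)$ is transitive on the nonzero isotropic vectors of $V_1$.

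This proves (13). In particular, $F^\sigma$ is invariant under every congruence subgroup that fixes $F$.

**Step 4: $F^\sigma$ is bounded.** By (13), we may replace $F$ by an element of $\mathcal F$ and consider only those $g=n_1(x)a_thk$ for which $e_1$ minimizes $\|g^{-1}v\|$ over nonzero isotropic $v\in L$. As $\|g^{-1}e_1\|^2=2/t^2$, Lemma 7 gives $t\gg1$.

Let $0\ne v\in L_1$. If $v$ is anisotropic, then $\|h^{-1}v\|\ge1$. If $v$ is isotropic, compare $e_1$ with $v+je_1$, where $j$ is the integer nearest to $(x,v)$. This gives $\|h^{-1}v\|^2\ge3/(2t^2)$.

So the lattices $t\,h^{-1}\Lambda_1$ are uniformly discrete. Since also $|y'|\gg1$, the quantity (12) is $O(t^{\ell+1}e^{-c_1t})$ for some $c_1>0$. It is therefore bounded. By Lemma 1(a), $F^\sigma$ is an automorphic form.

**Step 5: $F^\sigma$ is cuspidal.** A maximal rational parabolic is the stabilizer of a totally isotropic subspace. By (13), we may take this subspace to be $\mathbb Qe_1\oplus I_1$ with $I_1\subset V_1$. The unipotent radical then contains $n_1(x)$ for all $x\perp I_1$. Averaging over these elements keeps only the terms with $y\in I_1$. There are no such terms, since these $y$ are isotropic.

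**Conclusion.** By Proposition 6, the map $F\mapsto(a_{F|\gamma}(T))_{\gamma,T}$ embeds $S_\ell(\Gamma)$ as a finite-dimensional space of sequences. By (13) and (14), its image is stable under $\mathrm{Aut}(\mathbb C/\mathbb Q^{\rm ab})$.

Choose coordinates that restrict to a basis of the dual of this image. The corresponding dual basis of the image is fixed by every $\sigma$. Its entries therefore lie in the fixed field $\mathbb Q^{\rm ab}$. ∎

## 7. Proof of Theorem B

### 7.1 Embeddings

We embed $H$ in a group $G$ as in Theorem A.

1. Use the split groups $G_2\subset SO(4,3)\subset SO(4,4)$, so $n=4$.
2. Add a negative definite space to $V'$ to reach $n=7$.
3. Add a negative definite hermitian space, if needed, to reach signature $(2,\max(m,3))$. The result has Witt index 2. Take its trace form, so $n=\max(2m,6)$.

In each case the hypothesis on the weight is **$\ell>n$**.

From now on $H$ denotes the identity component of the real group. It is cut out in $G$ by polynomial equations over $\mathbb Q$. Every congruence subgroup of $H$ contains $\Gamma\cap H$ for some congruence subgroup $\Gamma$ of $G$.

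In these standard embeddings, a highest-root $SL_2$ of $H$ is a highest-root $SL_2$ of $G$. Choosing $e_1,e_2,f_1,f_2$ accordingly, we may assume that $(M\cap H)(N\cap H)$ is the Heisenberg parabolic of $H$ and that $Z\subset H$.

Choose the base point and orientation so that $K\cap H$ is maximal compact in $H$ and contains the distinguished $SU(2)$. A change of base point only right-translates all our functions, and (4) keeps its form. Then
$$\mathfrak p_{H,\mathbb C}=\mathbb C^2\otimes W_H\subset\mathbb C^2\otimes W,$$
so quaternionic functions restrict to quaternionic functions.

A cusp form on $G$ is bounded by a constant times any power of $\min_{0\ne v\in L}\|g^{-1}v\|$. Its restriction to $H$ is thus a rapidly decreasing automorphic form, hence a cusp form.

### 7.2 Restriction preserves arithmeticity

The map $p$ factors through the $H$-equivariant orthogonal projection $\mathfrak g\to\mathfrak h$. The projection of $X_T$ is determined by $\chi=\chi_T|_{N\cap H}$. So by (4), the nonzero function $W_T|_H$ depends only on $\chi$.

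These functions satisfy (1) for $M\cap H$. Fact W also holds for $H$, and the characters occurring in cusp forms lie in one $(M\cap H)$-orbit. For $G_2$ and the orthogonal groups this is in [P1]. For the unitary groups it is [HMY, Theorem 1.1 and Corollary 1.2]. On that orbit, $W_T|_H$ is therefore a fixed constant times the standard Whittaker function of $H$.

After absorbing this constant,
$$a_{F|_H}(\chi)=\sum_{T>0,\ \chi_T|_{N\cap H}=\chi}a_F(T).$$
The sum is finite. Indeed, its indices lie in a lattice and all give the same nonzero value $W_T(1)$, whereas $W_T(1)\to0$ as $T\to\infty$.

The same applies to all $H(\mathbb Q)$-translates. So arithmetic forms restrict to arithmetic forms.

### 7.3 Restriction is surjective

For $\ell\ge n$, the group $G$ has a discrete series representation $\Pi$ that contains $\tau$ exactly once and does not contain $\tau_1$ [GW]. Fix an isometric $K$-map $\iota:\tau\to\Pi$. By Lemma 1,
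$$\iota^*\Pi(g^{-1})\iota=\Phi(g).$$
Let $\Omega$ be the Casimir operator and put $\square=\Omega(\Pi)-\Omega$. We write $L^2(\Gamma\backslash G,\tau)$ for the square-integrable functions with $F(gk)=k^{-1}F(g)$.

**Lemma 9.** Let $\ell>n$ and let $\Gamma$ be a congruence subgroup. On $L^2(\Gamma\backslash G,\tau)$, the kernel of $\square$ is $S_\ell(\Gamma)$, and the rest of the spectrum lies in $[2,\infty)$.

*Proof.* Consider an irreducible unitary representation containing $\tau$. If it does not contain $\tau_1$, its $\tau$-matrix coefficient is quaternionic. That coefficient then equals $\Phi$, so the representation is $\Pi$.

Suppose it contains $\tau_1$. In the usual coordinates for $SO(4)\times SO(n)$, the highest weights of $\tau$ and $\tau_1$ are $(\ell,\ell;0,\dots)$ and $(\ell,\ell-1;1,0,\dots)$. The half-sums of compact and noncompact positive roots are
$$\rho_c=(1,0;\tfrac n2-1,\tfrac n2-2,\dots),\qquad\rho_{nc}=(\tfrac n2,\tfrac n2;0,\dots).$$
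The infinitesimal character of $\Pi$ is $\theta=(\ell,\ell;0,\dots)-\rho_{nc}+\rho_c$.

Parthasarathy's Dirac inequality [VZ, Lemma 4.2] says the following. If a unitary representation contains a $K$-type of highest weight $\xi$, and $\xi-\rho_{nc}$ is $K$-dominant, then its infinitesimal character has square length at most $|\xi-\rho_{nc}+\rho_c|^2$. For $\tau_1$ this bound is
$$|\theta+(0,-1;1,0,\dots)|^2=|\theta|^2-2(\ell-n).$$
So $\square\ge2$ on this representation.

The direct integral decomposition now gives the gap and identifies the kernel with the $\Pi$-isotypic part. That part is cuspidal by Wallach's theorem that square-integrable automorphic forms with tempered archimedean component are cuspidal [Wa, Theorem 4.3]. ∎

**Lemma 10.** Let $\varphi\ne0$ be a cusp form of weight $\ell\ge n$ on $\Delta\backslash H$. There is a quaternionic $\tilde\varphi\in L^2(\Delta\backslash G,\tau)$ with $\tilde\varphi|_H=\varphi$.

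*Proof.* Define $\iota':\tau\to L^2(\Delta\backslash H)$ by $\iota'(v)=\langle v,\varphi(\cdot)\rangle$. Scale $\varphi$ so that $\iota'$ is isometric. Its matrix coefficient is
$$v\mapsto\int_{\Delta\backslash H}\langle v,\varphi(x)\rangle\,\varphi(xh)\,dx,$$
which is quaternionic in $h$. By Lemma 1 for $H$, it equals $\Phi|_H$. So the closed $H$-span $\pi$ of $\iota\tau$ in $\Pi$ is unitarily isomorphic to the closed $H$-span of $\iota'\tau$.

The representation $\pi$ is irreducible. Indeed, if $S$ is a bounded operator commuting with $\pi(H)$, Lemma 1 shows that $\iota^*\pi(h^{-1})S\iota$ is a scalar multiple of $\Phi(h)$. This forces $S$ to be scalar.

Let $J:\Pi\to L^2(\Delta\backslash H)$ be the projection to $\pi$ followed by the isomorphism above. It takes smooth vectors continuously to smooth functions. Define
$$\langle v,\tilde\varphi(g)\rangle=(J\,\Pi(g)\iota v)(1).$$
This function is quaternionic, is left $\Delta$-invariant, and restricts to $\varphi$.

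Since $\Pi$ is square-integrable, Fubini's theorem shows that $\pi$ has a nonzero square-integrable matrix coefficient. For a unit vector $v$, Schur orthogonality for $\pi$ gives
$$\int_{\Delta\backslash G}|\langle v,\tilde\varphi\rangle|^2=\int_{H\backslash G}\|J\Pi(g)\iota v\|^2\,dg=\mathrm{const}\cdot\int_G|\langle\Pi(g)\iota v,\iota v\rangle|^2\,dg<\infty.\qquad∎$$

Now suppose that restriction is not surjective. The restrictions of cusp forms of all levels form an $H(\mathbb Q)$-stable space. By averaging, there is then a cusp form $\varphi\ne0$ on $H$ orthogonal to all of them. We may take its level to be $\Delta=\Gamma\cap H$, with $\Gamma\subset\Gamma_0$ a torsion-free congruence subgroup.

Put
$$\Gamma^{(j)}=\Delta\cdot\{\gamma\in\Gamma:\gamma\equiv1\bmod j!\}.$$
These congruence subgroups decrease. Their intersection is $\Delta$, since any element of the intersection satisfies the equations of $H$ modulo every integer.

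With $\alpha$ as in Lemma 1, define functions on $\Delta\backslash G$ by
$$u(g)=\int_H\alpha(h^{-1}g)^*\varphi(h)\,dh,\qquad u_{\rm abs}(g)=\int_H|\alpha(h^{-1}g)|\,|\varphi(h)|\,dh.$$
Then $u_{\rm abs}\in L^1(\Delta\backslash G)$. Moreover, the sum
$$\sum_{\gamma\in\Delta\backslash\Gamma}u_{\rm abs}(\gamma g)=\int_{\Delta\backslash H}|\varphi(h)|\sum_{\gamma\in\Gamma}|\alpha(h^{-1}\gamma g)|\,dh\tag{16}$$
is bounded in $g$. To see this, let $Q=\mathrm{supp}\,\alpha$. The inner sum has at most $\#(\Gamma\cap hQQ^{-1}h^{-1})$ nonzero terms. That number grows polynomially on Siegel sets, while $\varphi$ decreases rapidly.

In particular $u_{\rm abs}\in L^1\cap L^2$. If $F$ is quaternionic on $\Delta\backslash G$ and is either bounded or square-integrable, then unfolding and Lemma 1(b) give
$$\langle F,u\rangle_{\Delta\backslash G}=\langle F|_H,\varphi\rangle_{\Delta\backslash H}.\tag{17}$$

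Let $u_j=\sum_{\gamma\in\Delta\backslash\Gamma^{(j)}}u|\gamma$. By (16), the $u_j$ are uniformly bounded and converge pointwise to $u$. The norms
$$\|u_j\|^2_{\Gamma^{(j)}\backslash G}=\langle u,u_j\rangle_{\Delta\backslash G}$$
are therefore bounded. By (17) and the choice of $\varphi$, $u_j$ is orthogonal to $S_\ell(\Gamma^{(j)})$.

Let $s\in C_c^\infty(\Delta\backslash G,\tau)$, and let $s_j$ be its sum over $\Delta\backslash\Gamma^{(j)}$. For large $j$, the support of $s$ injects into $\Gamma^{(j)}\backslash G$. Lemma 9 then gives
$$|\langle s,u_j\rangle_{\Delta\backslash G}|=|\langle s_j,u_j\rangle_{\Gamma^{(j)}\backslash G}|\le\tfrac12\|\square s_j\|\,\|u_j\|\ll\|\square s\|_{\Delta\backslash G}.$$
Letting $j\to\infty$, we get $|\langle s,u\rangle|\ll\|\square s\|$, with a constant independent of $s$.

The manifold $\Delta\backslash G/K$ is complete, so $\square$ is essentially self-adjoint on compactly supported smooth sections. By Lemmas 1(a) and 10, $\tilde\varphi$ is square-integrable and $\square\tilde\varphi=0$. We can therefore let $s\to\tilde\varphi$ with $\square s\to0$ in $L^2$. This gives $\langle\tilde\varphi,u\rangle=0$.

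But (17) gives $\langle\tilde\varphi,u\rangle=\|\varphi\|^2\ne0$. This contradiction proves surjectivity.

By Theorem A and §7.2, every cusp form on $H$ is now a linear combination of arithmetic forms of some deeper level. Averaging over a finite quotient brings these forms to the original level and preserves arithmeticity. This proves Theorem B. ∎
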